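\documentclass[12pt,a4paper]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathbf{i}}

\begin{document}
\title[Recognition of locally nilpotent derivations]
{Recognition of locally nilpotent and locally finite derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in characteristic zero, local nilpotency and local
finiteness of a derivation of a finitely generated commutative algebra
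can be tested on a bounded number of iterates. The bound is a computable
function of the number of generators and of the degrees of the defining
polynomials. Hence both properties are decidable and Zariski closed. This
solves the recognition problems for locally nilpotent derivations and for
polynomial flows in every dimension. We also show that there is no such
bound for a single element, for birational flows, or uniformly in the
characteristic.
\end{abstract}
\maketitle

\noindent
{\em 2020 Math. Subj. Class.:} 13N15, 14R20, 12H05, 03C60

\section{Introduction}\label{s1}

A derivation $D$ of an algebra is usually given by its values on
generators, while its most useful properties concern all its iterates.
Recall that $D$ is {\em locally nilpotent} if every element is killed by
some power of $D$, and {\em locally finite} if every element lies in a
finite dimensional $D$-stable subspace. If $D$ has one of these
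properties, then computing iterates will eventually confirm it. If it does
not, the computation gives no indication of when to stop. The
{\em recognition problem} asks for a test which terminates in both cases.

Locally nilpotent derivations of the coordinate ring of an affine variety
correspond to actions of the additive group, see \cite{Fr}. Locally finite
derivations of a polynomial algebra are the vector fields whose flow is
polynomial in the initial conditions, see \cite{CZ}. For the plane, the two
classes were classified by Rentschler \cite{Re} and by Bass and Meisters
\cite{BM}, and van den Essen solved both recognition problems, see
\cite{E1} and \cite[Chapter~1]{E2}. For example, a derivation of
$\C[z_1,z_2]$ with coefficients of degree at most $d$ is locally nilpotent
if and only if its $(d+2)$-nd power kills $z_1$ and $z_2$. To the best of
our knowledge, neither an algorithm nor the existence of any bound of this
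kind was known in three or more variables. Our main result gives both, for
all finitely generated commutative algebras.

\begin{theorem}\label{main}
Let $n$ and $d$ be positive integers.
\begin{enumerate}[$($i$)$]
\item\label{main.1} There is an integer $N=N(n,d)$ with the following
property. Let $\Bbbk$ be a field of characteristic zero, let
$R=\Bbbk[z_1,\dots,z_n]/I$, where $I$ is generated by polynomials of degree
at most $d$, and let $D$ be a $\Bbbk$-derivation of $R$ such that each
$Dz_j$ is represented by a polynomial of degree at most $d$. Then:
\begin{enumerate}[$($a$)$]
\item $D$ is locally finite if and only if, for every $j$, the elements
$z_j,Dz_j,\dots,D^Nz_j$ are linearly dependent over $\Bbbk$;
\item $D$ is locally nilpotent if and only if $D^Nz_j=0$ for every $j$.
\end{enumerate}
\item\label{main.2} The number $N(n,d)$ can be chosen to be a computable
function of $n$ and $d$.
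\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\Bbbk$ be a field of characteristic zero.
\begin{enumerate}[$($i$)$]
\item\label{cor.1} If $\Bbbk$ is computable, for example $\Bbbk=\Q$, then
there is an algorithm which, given $R$ and $D$ as above, decides whether
$D$ is locally nilpotent and whether it is locally finite.
\item\label{cor.2} Let $R$ be a finitely generated commutative
$\Bbbk$-algebra. In every finite dimensional space of derivations of $R$,
the locally nilpotent ones form a Zariski closed subset, and so do the
locally finite ones.
\end{enumerate}
\end{corollary}

In the language of \cite{FK}, the second claim says that the locally
nilpotent and the locally finite vector fields on an affine variety form
closed subsets of the ind-variety of all vector fields.

The proof has a parallel in the characterization of simple highest weight
modules by Mazorchuk and Zhao \cite{MZ}. There, local nilpotency is first
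applied to auxiliary vectors in order to obtain a uniform vanishing
statement. A parameter is then shown to be rigid, because otherwise it
could be given a transcendental value, and this leads to a contradiction.
Here the auxiliary vectors come from first order deformations of $D$, and
the parameter is the growth exponent of a trajectory. The freedom to choose
the exponent transcendental comes from the model theory of transseries,
due to Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}, and from
a theorem of Scanlon \cite{Sc}. The contradiction comes from the classical
device of Frobenius: differentiating with respect to an exponent produces
a logarithm.

Theorem~\ref{main}\eqref{main.1} is proved in Section~\ref{s2}.
Theorem~\ref{main}\eqref{main.2} and Corollary~\ref{cor} are proved in
Section~\ref{s3}. In Section~\ref{s4} we give a lower bound for $N$ and
show that several natural extensions of the theorem are false.

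\section{Proof of Theorem~\ref{main}\eqref{main.1}}\label{s2}

\subsection{The idea of the proof}\label{s2.1}

If $D$ is locally nilpotent, then its trajectories are polynomials in the
time $t$, and we have to bound their degrees. In the field of transseries
one cannot say by a first order formula that a solution is a polynomial.
One can, however, say that it grows like $t^a$, and that all solutions of
all first order deformations of the equation also grow like powers of $t$.
The set of exponents $a$ arising in this way is therefore a finite union of
points and intervals. It contains no transcendental number, since
differentiating with respect to such an exponent would give a deformed
solution which grows like $t^a\log t$. So the set is finite.

For a locally finite $D$, we first multiply $D$ by a positive power of a
new variable $u$. The leading coefficients of the trajectories with respect
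to $u$ are then polynomials in $t$, and the same argument applies to them.

\subsection{Transseries}\label{s2.2}

Let $\T$ be the ordered differential field of logarithmic-exponential
transseries in an infinitely large variable $t$. Its derivation is
$f\mapsto f'=df/dt$. Its construction is recalled in
Subsection~\ref{s2.3}. The word {\em definable} means first order definable
with parameters. We need the following results, see
\cite[Chapters~14--16 and Appendix~A]{ADH}, in particular Section~16.6
there.

\begin{theorem}[Aschenbrenner, van den Dries, van der Hoeven]\label{adh}
\leavevmode
\begin{enumerate}[$($a$)$]
\item\label{adh.1} The field $\T$ is real closed, its field of constants is
$\R$, and every equation $y^{(m)}+a_1y^{(m-1)}+\dots+a_my=b$ over $\T$ has
a solution in $\T$.
\item\label{adh.2} Every subset of $\R$ which is definable in the
differential field $\T$ is a finite union of points and intervals.
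\item\label{adh.3} The first order theory of $\T$ is decidable.
\end{enumerate}
\end{theorem}

Let $\ii$ be the imaginary unit. For $f,g\in\T[\ii]$ we write $f\prec g$ if
$|f|<c|g|$ for all real $c>0$, and $f\sim g$ if $f-g\prec g$. By
Theorem~\ref{adh}\eqref{adh.1}, the order of $\T$ and these two relations
can be expressed in terms of the differential field structure.

For a differential field $\mathbf{k}$, let $\mathbf{k}((u^{\Q}))$ be the
field of series $\sum_{\gamma\in\Q}f_\gamma u^\gamma$ with
$f_\gamma\in\mathbf{k}$ and with well ordered support. It carries the
coefficientwise derivation and the $u$-adic valuation $v$. We regard it as
a structure with three sorts: the valued differential field, the
differential residue field $\mathbf{k}$ and the value group $\Q$. The next
result is due to Scanlon \cite{Sc}. We use it in the form given in
\cite[Chapter~8]{ADH}.

\begin{theorem}[Scanlon]\label{sc}
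Let $\mathbf{k}$ be a differential field of characteristic zero in which
every equation $y^{(m)}+a_1y^{(m-1)}+\dots+a_my=b$ has a solution.
\begin{enumerate}[$($a$)$]
\item\label{sc.1} Every subset of the residue field $\mathbf{k}$ which is
definable in $\mathbf{k}((u^{\Q}))$ is definable in the differential field
$\mathbf{k}$.
\item\label{sc.2} The complete theory of $\mathbf{k}((u^{\Q}))$ is
axiomatized by the recursive list of axioms for differential-henselian
valued differential fields with many constants, together with the theories
of the differential field $\mathbf{k}$ and of the ordered group $\Q$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{adh}\eqref{adh.1}, this applies to $\mathbf{k}=\T$. Set
\begin{displaymath}
\K=\T((u^{\Q})),\qquad \LL=\K[\ii]=\T[\ii]((u^{\Q})),\qquad
\F=\C((u^{\Q})).
\end{displaymath}
Then $\F$ is the field of constants of $\LL$. The {\em leading coefficient}
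of a nonzero $x\in\LL$ is its coefficient of $u^{v(x)}$. We say that $x$
{\em has exponent} $a\in\R$ if its leading coefficient $f$ satisfies
$f\sim ct^a$ for some nonzero $c\in\C$.

Identify $\LL$ with $\K^2$. Then the relation ``$x$ has exponent $a$'' is
definable in $\K$ without parameters. Indeed, it holds if and only if there
are $\theta,w\in\T$ and $b\in\F$ such that
\begin{displaymath}
\theta'=1,\qquad w\neq0,\qquad \theta w'=aw,\qquad v(bx)=0,
\end{displaymath}
and the residue $f$ of $bx$ satisfies $f\sim w$. Here we use that
$\theta\in t+\R$, that $w$ is a real multiple of $\theta^a$, and that
$\theta^a\sim t^a$.

\subsection{Differentiation of exponents}\label{s2.3}

We recall the construction of $\T$ from \cite[Appendix~A]{ADH}. Put
$\ell_0=t$ and $\ell_{m+1}=\log\ell_m$. For $m,h\geq0$ one defines an
ordered field $E_{m,h}$ and an additive subgroup $A_{m,h}\subset E_{m,h}$
by induction on $h$.

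The field $E_{m,0}$ consists of the series $\sum_{r\in\R}c_r\ell_m^r$ with
real coefficients and with reverse well ordered support. The subgroup
$A_{m,0}$ consists of the series in which only $r>0$ occur. The field
$E_{m,h+1}$ consists of the series
\begin{displaymath}
\sum_{\alpha\in A_{m,h}}f_\alpha e^\alpha,\qquad f_\alpha\in E_{m,h},
\end{displaymath}
with reverse well ordered support. Such a series is $\prec1$ if only
$\alpha<0$ occur in it. The subgroup $A_{m,h+1}$ consists of the series in
which only $\alpha>0$ occur.

The identification $\ell_m^r=e^{r\ell_{m+1}}$ gives inclusions
$E_{m,h}\subset E_{m+1,h+1}$ and $A_{m,h}\subset A_{m+1,h+1}$, which respect
these expansions. The field $\T$ is the union of all $E_{m,h}$. Series are
differentiated term by term, with $(e^\alpha)'=\alpha'e^\alpha$.

\begin{lemma}\label{lemder}
Every derivation $\partial$ of the field $\R$ extends to a derivation of
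$\T$ such that:
\begin{enumerate}[$($a$)$]
\item\label{lemder.1} $\partial(t^a)=(\partial a)\,t^a\log t$ for all
$a\in\R$;
\item\label{lemder.2} $f\prec1$ implies $\partial f\prec1$;
\item\label{lemder.3} $\partial(f')=(\partial f)'$ for all $f\in\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\partial:E_{m,h}\to E_{m+1,h+1}$ by induction on $h$, using
\begin{align}
\partial\sum_r c_r\ell_m^r
&=\sum_r\big(\partial c_r+c_r(\partial r)\ell_{m+1}\big)\ell_m^r,
\label{eq1}\\
\partial\sum_\alpha f_\alpha e^\alpha
&=\sum_\alpha(\partial f_\alpha+f_\alpha\,\partial\alpha)e^\alpha.
\label{eq2}
\end{align}
The supports do not grow, so the right hand sides make sense. Since
$r\mapsto\partial r$ and $\alpha\mapsto\partial\alpha$ are additive, these
maps satisfy the Leibniz rule. They are clearly compatible with the
inclusions $E_{m,h}\subset E_{m,h+1}$.

By \eqref{eq1}, we have $\partial\ell_m=0$ for all $m$. Hence \eqref{eq1}
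is the special case of \eqref{eq2} in which $\alpha=r\ell_{m+1}$. By
induction on $h$, the maps are therefore also compatible with the
inclusions $E_{m,h}\subset E_{m+1,h+1}$. We obtain a derivation of $\T$,
and \eqref{lemder.1} holds by \eqref{eq1}.

If $f\in E_{m,0}$ and $f\prec1$, then only $r<0$ occur in \eqref{eq1}, so
$\partial f\prec1$. If $f\in E_{m,h+1}$ and $f\prec1$, then
$f=f_0+\sum_{\alpha<0}f_\alpha e^\alpha$, where $f_0\in E_{m,h}$ and
$f_0\prec1$. By \eqref{eq2}, we have $\partial f-\partial f_0\prec1$. So
\eqref{lemder.2} follows by induction on $h$.

Finally, fix $m$ and let $\delta=d/d\ell_m$. Both $\partial\delta$ and
$\delta\partial$ send $c\,\ell_m^r$ to
\begin{displaymath}
\big(r\,\partial c+c\,\partial r+cr(\partial r)\ell_{m+1}\big)\ell_m^{r-1}.
\end{displaymath}
Hence $[\partial,\delta]$ vanishes on $E_{m,0}$. Moreover,
\begin{displaymath}
[\partial,\delta]\sum_\alpha f_\alpha e^\alpha=
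\sum_\alpha\big([\partial,\delta]f_\alpha+
f_\alpha\,[\partial,\delta]\alpha\big)e^\alpha,
\end{displaymath}
so $[\partial,\delta]$ vanishes on all $E_{m,h}$. Since
$d/dt=(\ell_0\cdots\ell_{m-1})^{-1}\delta$ and $\partial$ kills every
$\ell_j$, we get \eqref{lemder.3}.
\end{proof}

Extend $\partial$ to $\T[\ii]$ by $\partial\ii=0$, and then to $\LL$
coefficientwise. The result is a derivation of $\LL$ which commutes with
$d/dt$ and preserves $\F$.

\begin{lemma}\label{lemlog}
If $x\in\LL$ has exponent $a$ and $\partial a\neq0$, then $\partial x$ is
nonzero and has no exponent.
\end{lemma}

\begin{proof}
The leading coefficient of $x$ has the form $f=t^a(c+g)$, where $c$ is a
nonzero complex number and $g\prec1$. By Lemma~\ref{lemder},
\begin{displaymath}
\partial f=t^a\big((\partial a)(c+g)\log t+\partial c+\partial g\big)
\sim c(\partial a)\,t^a\log t.
\end{displaymath}
In particular, $\partial f\neq0$, so $\partial f$ is the leading
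coefficient of $\partial x$. As $t^a\log t$ is not equivalent to a constant
multiple of a power of $t$, the claim follows.
\end{proof}

\subsection{Tame systems}\label{s2.4}

Fix $n$ and $d$, and put $r=\binom{n+d}{n}$. A {\em system} over a
commutative $\Q$-algebra $A$ is a collection $s=(F_l,P_j,G_{lk})$ of
polynomials of degree at most $d$ in $A[z_1,\dots,z_n]$, where
$1\leq j\leq n$ and $1\leq l,k\leq r$, such that
\begin{equation}\label{eq3}
\sum_{j=1}^n P_j\frac{\partial F_l}{\partial z_j}
=\sum_{k=1}^r G_{lk}F_k\qquad\text{for all }l.
\end{equation}
It defines the algebra $R_s=A[z_1,\dots,z_n]/(F_1,\dots,F_r)$ and the
$A$-derivation $D_s$ of $R_s$ with $D_sz_j=P_j$.

Let $B$ be a differential $A$-algebra in which $A$ consists of constants. A
{\em solution} of $s$ in $B$ is an element $x\in B^n$ such that $F_l(x)=0$
and $x_j'=P_j(x)$ for all $l$ and $j$. Equivalently, it is an $A$-algebra
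homomorphism $R_s\to B$ which intertwines $D_s$ with the derivation of $B$.

Let $\varepsilon$ be a constant with $\varepsilon^2=0$. A
{\em deformation} of a system $s$ over $\F$ is a system over
$\F[\varepsilon]$ which reduces to $s$ modulo $\varepsilon$. We call $s$
{\em tame} if, for every deformation of $s$ and every solution
$x+\varepsilon y$ of this deformation in $\LL[\varepsilon]$, each nonzero
coordinate of $y$ has an exponent. Denote by $\Sigma(n,d)$ the set of all
real numbers which occur as the exponent of a coordinate of a solution in
$\LL$ of a tame system.

\begin{proposition}\label{propfin}
The set $\Sigma(n,d)$ is finite.
\end{proposition}

\begin{proof}
Systems, deformations and solutions are tuples of fixed length. They are
subject to finitely many polynomial and differential equations. By
Subsection~\ref{s2.2}, the set $\Sigma(n,d)$ is therefore a subset of the
residue field $\T$ which is definable in $\K$. By
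Theorem~\ref{sc}\eqref{sc.1} and Theorem~\ref{adh}\eqref{adh.2}, it is a
finite union of points and intervals.

Assume that it is infinite. Then it contains an interval, and hence a
transcendental number $a$. Let $s$ be a tame system with a solution $x$
such that $x_j$ has exponent $a$. Choose a derivation $\partial$ of $\R$
with $\partial a=1$ and extend it to $\LL$ as in Subsection~\ref{s2.3}.

The map $\mathrm{id}+\varepsilon\partial:\LL\to\LL[\varepsilon]$ is a
homomorphism of differential rings, and it sends $\F$ to $\F[\varepsilon]$.
Applying it to the coefficients of $s$, we obtain a deformation of $s$.
Applying it to $x$, we obtain the solution $x+\varepsilon\,\partial x$ of
this deformation. By Lemma~\ref{lemlog}, the coordinate $\partial x_j$ is
nonzero and has no exponent. This contradicts the tameness of $s$.
\end{proof}

We fix a positive integer $M=M(n,d)$ such that $a\leq M$ for all
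$a\in\Sigma(n,d)$.

\subsection{The action of a locally finite derivation}\label{s2.5}

In this subsection and the next one, $(F_l,P_j,G_{lk})$ is a system over
$\C$. We denote its algebra by $R$ and its derivation by $D$, and we assume
that $D$ is locally finite.

\begin{lemma}\label{lemtame}
Let $\eta=u^\tau$, where $\tau$ is a positive rational number. Then the
system $s=(F_l,\eta P_j,\eta G_{lk})$ over $\F$ is tame.
\end{lemma}

\begin{proof}
Call a polynomial in $\F[\xi]$ {\em distinguished} if it is monic and all
its other coefficients have positive valuation. Products of distinguished
polynomials are distinguished.

We have $R_s=R\otimes_{\C}\F$ and $D_s=\eta D$. For $f\in R$ there is a
monic $q\in\C[\xi]$ with $q(D)f=0$. The polynomial
$\eta^{\deg q}q(\xi/\eta)$ is distinguished, and its value at $D_s$ kills
$f$. Hence every element of $R_s$ is killed by a distinguished polynomial
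in $D_s$.

Consider a deformation of $s$, with algebra $\tilde R$ and derivation
$\tilde D$. Then $\tilde R/\varepsilon\tilde R=R_s$. So, for
$f\in\tilde R$, there is a distinguished $q_1$ such that
$q_1(\tilde D)f=\varepsilon g$ for some $g\in\tilde R$. There is also a
distinguished $q_2$ such that $q_2(\tilde D)g\in\varepsilon\tilde R$. Then
$q_2(\tilde D)q_1(\tilde D)f=0$. Thus every element of $\tilde R$ is killed
by a distinguished polynomial in $\tilde D$.

Let $x+\varepsilon y$ be a solution of the deformation. Applying the above
to $f=z_j$, we find a distinguished $q$ with
$q(d/dt)(x_j+\varepsilon y_j)=0$, and hence with $q(d/dt)\,y_j=0$. Assume
that $y_j\neq0$, let $g$ be its leading coefficient and let $m=\deg q$. The
coefficient of $u^{v(y_j)}$ in $q(d/dt)\,y_j$ equals $g^{(m)}$. So
$g^{(m)}=0$, that is, $g$ is a nonzero element of $\C[t]$. Hence $y_j$ has
an exponent.
\end{proof}

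Let $X\subset\C^n$ be the common zero set of the $F_l$, and let
$X(\F)\subset\F^n$ be their common zero set over $\F$.

\begin{lemma}\label{lemval}
For all $c\in X(\F)$, all $j$ and all $k\geq0$ we have
\begin{displaymath}
v\big((D^kz_j)(c)\big)\geq\min_{0\leq l\leq M}v\big((D^lz_j)(c)\big).
\end{displaymath}
\end{lemma}

\begin{proof}
Put $w_k=v\big((D^kz_j)(c)\big)\in\Q\cup\{\infty\}$. The elements
$(D^kz_j)(c)$ lie in a finite dimensional complex subspace of $\F$, so the
$w_k$ take only finitely many values. If all of them are infinite, there is
nothing to prove. Otherwise, let $k_0$ be the first index at which the
minimal value is attained. We have to show that $k_0\leq M$.

Choose a rational $\tau>0$ such that $k_0\tau<w_k-w_{k_0}$ for all $k<k_0$.
Then
\begin{equation}\label{eq4}
k\tau+w_k>k_0\tau+w_{k_0}\qquad\text{for all }k\neq k_0.
\end{equation}
Let $\eta=u^\tau$. For $f\in R$, set
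\begin{displaymath}
\varphi(f)=\sum_{k\geq0}\frac{\eta^kt^k}{k!}\,(D^kf)(c).
\end{displaymath}
By local finiteness, the valuations of the $(D^kf)(c)$ are bounded from
below, so this series converges $u$-adically in $\LL$. By the Leibniz rule,
$\varphi:R\to\LL$ is an algebra homomorphism, and
$\varphi(f)'=\eta\,\varphi(Df)$. Hence $(\varphi(z_1),\dots,\varphi(z_n))$
is a solution of the tame system of Lemma~\ref{lemtame}.

By \eqref{eq4}, the leading coefficient of $\varphi(z_j)$ is a nonzero
complex multiple of $t^{k_0}$. Therefore $k_0\in\Sigma(n,d)$, and so
$k_0\leq M$.
\end{proof}

\subsection{Case of functions on a variety}\label{s2.6}

Put $b=1+M(d-1)$. For $l\leq M$, the element $D^lz_j$ is represented by a
complex polynomial of degree at most $b$. By Lemma~\ref{lemval}, the
restriction of every $D^kz_j$ to $X$ belongs to the space $W$ of regular
functions $f$ on $X$ which satisfy
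\begin{equation}\label{eq5}
v(f(c))\geq b\min\{0,v(c_1),\dots,v(c_n)\}
\qquad\text{for all }c\in X(\F).
\end{equation}

\begin{lemma}\label{lemdim}
We have $\dim W\leq d^n\binom{bd^n+n}{n}$.
\end{lemma}

\begin{proof}
By the B\'ezout inequality, the degrees of the irreducible components of
$X$ add up to at most $d^n$. So it is enough to show that, for each
component $Y$, the restrictions of the elements of $W$ to $Y$ span a space
of dimension at most $\binom{bd^n+n}{n}$. This is clear if $Y$ is a point.
Otherwise, fix a smooth point $p\in Y$. Let $f\in W$ be nonzero on $Y$, and
let $\mu$ be the order of vanishing of $f|_Y$ at $p$.

Intersect $Y$ with a general affine subspace of codimension $\dim Y-1$
through $p$, and let $C$ be the component of the intersection which
contains $p$. Then $C$ is a curve of degree at most $d^n$, it is smooth at
$p$, and $f|_C$ vanishes at $p$ to order exactly $\mu$.

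Each point of the smooth projective model of $C$ gives, by expansion in a
local parameter, a point of $X(\F)$. By \eqref{eq5}, the order of the pole
of $f$ at such a point is at most $b$ times the largest order of a pole of
a coordinate function. These largest orders add up to $\deg C$. Hence
$f|_C$ has at most $bd^n$ poles, counted with multiplicities, and so
$\mu\leq bd^n$.

Thus $f|_Y$ is determined by its jet of order $bd^n$ at $p$. The space of
such jets has dimension at most $\binom{bd^n+n}{n}$.
\end{proof}

Now let $R$ and $D$ be as in Theorem~\ref{main}\eqref{main.1}, with
$\Bbbk=\C$. We may choose generators $F_l$ of $I$ which are linearly
independent and have degree at most $d$, so there are at most
$\binom{n+d}{n}$ of them. Since $D$ is a derivation of $R$, there exist
polynomials $G_{lk}$ satisfying \eqref{eq3}. By Hermann's bound for ideal
membership \cite{He,Se}, they can be chosen of degree bounded by a
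computable function of $n$ and $d$. After increasing $d$ to this bound and
adding zero polynomials to the list of the $F_l$, we see that $R$ and $D$
come from a system. So we have proved the following statement.

\begin{proposition}\label{propred}
There is an integer $N_0(n,d)$ with the following property. Let $R$ and $D$
be as in Theorem~\ref{main}\eqref{main.1}, with $\Bbbk=\C$, and assume that
$D$ is locally finite. Then, for each $j$, the functions defined by
$D^kz_j$, $k\geq0$, on the zero set of $I$ span a space of dimension at
most $N_0(n,d)$.
\end{proposition}

\subsection{Completion of the proof}\label{s2.7}

The elements on which a derivation acts locally finitely form a subalgebra,
and so do those on which it acts locally nilpotently. This gives both
``if'' statements of Theorem~\ref{main}\eqref{main.1}.

For the converse statements, it is enough to find $N(n,d)$ such that, for
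every locally finite $D$, the span $V_j$ of all $D^kz_j$ has dimension at
most $N(n,d)$. Indeed, this gives (a) at once. If $D$ is locally nilpotent,
then it is nilpotent on $V_j$, and (b) follows.

The data $R$ and $D$ are defined over a finitely generated subfield of
$\Bbbk$, which embeds into $\C$. The dimension of $V_j$ does not change
under extension of scalars. So we may assume that $\Bbbk=\C$. If $R$ is
reduced, we are done by Proposition~\ref{propred}. To deal with nilpotent
elements, we use two classical results.

First, there is an integer $e$, computable from $n$ and $d$, such that $I$
has a primary decomposition $I=\bigcap_i\mathfrak{q}_i$ with
$(\sqrt{\mathfrak{q}_i})^e\subset\mathfrak{q}_i$ for all $i$, see
\cite{He,Se}. Second, if $\mathfrak{q}$ is a primary ideal of
$\C[z_1,\dots,z_n]$ with $(\sqrt{\mathfrak{q}})^e\subset\mathfrak{q}$, then
$\mathfrak{q}$ is the intersection of the ideals
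$\mathfrak{q}+\mathfrak{m}^e$, where $\mathfrak{m}$ runs through the
maximal ideals, see \cite{EH}.

It follows that, for every nonzero $f\in R$, there is a maximal ideal
$\mathfrak{m}$ of $R$ with $f\notin\mathfrak{m}^e$. The module
$R/\mathfrak{m}^e$ has dimension at most $m=\binom{n+e-1}{n}$. Adding
copies of $R/\mathfrak{m}$ to it, we obtain an $R$-module of dimension
exactly $m$ on which $f$ acts as a nonzero operator.

Let $Z_1,\dots,Z_n$ be generic $m\times m$ matrices. Let $S$ be the
quotient of the polynomial algebra in their entries by the entries of all
$[Z_i,Z_j]$ and of all $F_l(Z_1,\dots,Z_n)$. We have the universal
representation $R\to\mathrm{Mat}_m(S)$, which we write as
$f\mapsto(f_{\alpha\beta})$. The map
\begin{displaymath}
R\to\mathrm{Mat}_m(S[\varepsilon]),\qquad
f\mapsto\big(f_{\alpha\beta}+\varepsilon(Df)_{\alpha\beta}\big),
\end{displaymath}
is an algebra homomorphism. By the universal property of $S$, there is
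therefore a derivation $\hat D$ of $S$ with
$\hat D(f_{\alpha\beta})=(Df)_{\alpha\beta}$ for all $f\in R$. It acts
locally finitely on the generators $(z_j)_{\alpha\beta}$, and hence on $S$.
The relations of $S$ and the values of $\hat D$ on these $nm^2$ generators
have degree at most $\max\{d,2\}$.

The complex points of $S$ are the $m$-dimensional matrix representations of
$R$. By the choice of $m$, an element $f\in R$ is thus determined by the
$m^2$ functions which the $f_{\alpha\beta}$ define on these points.
Applying Proposition~\ref{propred} to $S$ and $\hat D$, we get
\begin{equation}\label{eq6}
\dim V_j\leq m^2\,N_0\big(nm^2,\max\{d,2\}\big).
\end{equation}
We take the right hand side as $N(n,d)$. This completes the proof of
Theorem~\ref{main}\eqref{main.1}.

\section{Proof of Theorem~\ref{main}\eqref{main.2} and of
Corollary~\ref{cor}}\label{s3}

\subsection{Computability of the bound}\label{s3.1}

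By Theorem~\ref{adh}\eqref{adh.3}, the theory of $\T$ is decidable, and so
is the theory of the ordered group $\Q$. By Theorem~\ref{sc}\eqref{sc.2},
the complete theory of $\K$ is then recursively axiomatized. Hence it is
decidable.

Given $n$ and $d$, the definitions in Subsections~\ref{s2.2} and~\ref{s2.4}
provide an explicit formula without parameters which defines $\Sigma(n,d)$
in $\K$. So, for $M=1,2,\dots$, we can decide the sentence
\begin{center}
``every $a\in\Sigma(n,d)$ satisfies $a\leq M$''.
\end{center}
By Proposition~\ref{propfin}, it is true for some $M$, and we take the
first such $M$ as $M(n,d)$. The numbers $N_0(n,d)$ and $N(n,d)$ are
obtained from the function $M$ by Lemma~\ref{lemdim}, by \eqref{eq6} and by
the computable bounds of \cite{He,Se}. This proves
Theorem~\ref{main}\eqref{main.2}.

\subsection{Decidability and closedness}\label{s3.2}

To prove Corollary~\ref{cor}\eqref{cor.1}, compute $N=N(n,d)$ and a
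Gr\"obner basis of $I$. Then compute the normal forms of $D^kz_j$ for all
$j$ and all $k\leq N$. The two conditions of
Theorem~\ref{main}\eqref{main.1} can now be checked by linear algebra.

To prove Corollary~\ref{cor}\eqref{cor.2}, fix a presentation of $R$. For a
finite dimensional space $\mathcal{V}$ of derivations, one value of $d$,
and hence one value of $N$, works for all $D\in\mathcal{V}$. Each map
$D\mapsto D^kz_j$ is a polynomial map from $\mathcal{V}$ to a finite
dimensional subspace of $R$. So the condition in (b) is given by polynomial
equations, and the condition in (a) is given by the vanishing of minors.

\section{Some (counter)examples}\label{s4}

\subsection{A lower bound}\label{s4.1}

Consider the derivation of $\C[z_1,\dots,z_n]$ given by $Dz_1=1$ and
$Dz_{j+1}=z_j^d$. It is locally nilpotent. If $a_j$ denotes the largest $k$
with $D^kz_j\neq0$, then $a_1=1$ and $a_{j+1}=da_j+1$. Hence
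\begin{displaymath}
N(n,d)>1+d+\dots+d^{n-1}.
\end{displaymath}
For $n=2$ this matches the bound $d+2$ quoted in the introduction. Our
proof gives an algorithm for computing an admissible $N(n,d)$, but it gives
no explicit formula. We do not know whether $N(n,d)$ can be chosen
polynomial in $d$ for fixed $n$.

\subsection{Single elements and birational flows}\label{s4.2}

For $a\in\C$, define a derivation $D_a$ of $\C[w,y]$ by $D_aw=-w^2$ and
$D_ay=awy$. Its coefficients have degree at most two, and
\begin{displaymath}
D_a^k\,y=a(a-1)\cdots(a-k+1)\,w^ky.
\end{displaymath}
So $y$ is killed by a power of $D_a$ exactly when $a$ is a nonnegative
integer, and the smallest such power is then $a+1$. Thus, for a single
element, neither the bound of Theorem~\ref{main} nor the closedness of
Corollary~\ref{cor} holds.

For these values of $a$, the flow
\begin{displaymath}
(w,y)\mapsto\Big(\frac{w}{1+tw},\;y(1+tw)^a\Big)
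\end{displaymath}
is a birational action of the additive group, and its degree is unbounded
as $a$ varies. So the bound does not extend to birational flows either. The
step which fails is Lemma~\ref{lemtame}. Indeed, the deformation
$D_{a+\varepsilon}$ has the solution $(t^{-1},\,t^a+\varepsilon t^a\log t)$.

\subsection{Positive characteristic}\label{s4.3}

Over a field of characteristic $p>0$, consider the derivation
$D=w^2\,d/dw$ of the polynomial algebra in $w$. We have
$D^kw=k!\,w^{k+1}$. Hence $D^p=0$, while $D^{p-1}w\neq0$. Therefore no bound
as in Theorem~\ref{main} can be independent of the characteristic, already
for $n=1$ and $d=2$.

\subsection{Replacing derivations by automorphisms}\label{s4.4}

One may ask whether the iterates of a locally finite polynomial
automorphism have degree bounded in terms of the dimension and of the
degree of the automorphism, compare \cite{FM}. Theorem~\ref{main} bounds
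the degree of $\exp D$ in terms of that of a locally nilpotent $D$. It does
not bound the degree of $D$ in terms of that of $\exp D$, and so it does
not answer this question. Our method would require an analogue of
Theorem~\ref{adh}\eqref{adh.2} for difference equations, and we do not know
whether a suitable analogue exists.

\end{document}
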